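\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\textbf{Unique continuation for the Monge-Amp\`ere equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study whether two convex solutions of
\[
\det\nabla^2u=f
\]
which agree on an open set must agree everywhere. Mooney proved this for positive $f\in C^{1,\gamma}$, and left open the case in which $f$ only lies between two positive constants. We show that the answer is yes in dimension two and no in every dimension $n\ge3$. Moreover, for $n\ge 3$ and positive $f\in C^\al$, unique continuation holds if $\al>1/2$ and fails if $\al<1/2$. The counterexamples are assembled from exact solutions which the partial Legendre transform produces out of a linear equation.
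\end{abstract}

\section{Introduction}

A classical theorem of Aronszajn-Krzywicki-Szarski \cite{AKS} says that a nontrivial solution of a second order linear elliptic equation with Lipschitz coefficients cannot vanish on an open set. In the plane, uniform ellipticity alone is enough; see Alessandrini-Magnanini \cite{AM}. In dimension $\ge3$, Pli\'s \cite{P} found counterexamples whose coefficients are H\"older continuous with every exponent less than one. Examples in divergence form were given by Miller \cite{Mi}, and by Mandache \cite{Ma} for every such exponent.

The corresponding question for the Monge-Amp\`ere equation
\begin{equation}\label{eq:ma}
\det\nabla^2u=f\quad\mbox{in }\Omega\subset\R^n
\end{equation}
is whether two convex generalized (or Alexandrov) solutions which coincide on an open set are identical. Such solutions can be singular when $n\ge3$, even if $f\equiv1$. Mooney \cite{M1} showed that the singular set has zero $(n-1)$-dimensional Hausdorff measure, and deduced from the linear theory that unique continuation holds for positive $f\in C^{1,\gamma}$. In \cite[Section 6]{M2} he recorded as open the case
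\begin{equation}\label{eq:pinch}
0<\lambda\le f\le\lambda^{-1}.
\end{equation}
The linear theory does not decide this case. The difference of two solutions satisfies an equation with rough coefficients, but these coefficients are cofactors of Hessians, and cannot be prescribed freely as in \cite{P,Mi,Ma}.

We answer this question in all dimensions, and find the critical H\"older exponent. It is $1/2$, in contrast with the exponent $1$ for linear equations.

\begin{thm}\label{thm:no}
Let $n\ge3$, $0<\al<1/2$ and $\delta>0$. There exist convex functions $u,v\in C^{2,\al}(\overline B_1)$ with $\|\nabla^2u-I\|_{C^\al}+\|\nabla^2v-I\|_{C^\al}\le\delta$ such that
\[
\det\nabla^2u=\det\nabla^2v\quad\mbox{in }B_1,\qquad u=v=\tfrac12|x|^2\quad\mbox{in }B_1\cap\{x_n\ge0\},
\]
and $u-v$ does not vanish identically in any neighborhood of the origin.
\end{thm}

\begin{thm}\label{thm:yes}
Let $\Omega$ be an open convex set, and $u,v$ be convex generalized solutions of \eqref{eq:ma} which coincide on a nonempty open set. Then $u\equiv v$ in each of the following cases:
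\begin{itemize}
\item[(i)] $n\ge2$, $f>0$ and $f\in C^\al_{loc}(\Omega)$ for some $\al>1/2$;
\item[(ii)] $n=2$ and $f$ is a measurable function satisfying \eqref{eq:pinch}.
\end{itemize}
\end{thm}

We do not settle the endpoint $\al=1/2$, $n\ge3$.

Our starting point is the method of Jin-Xiong \cite{JX}. They classified the entire solutions of $\det\nabla^2u=|x_1|^\gamma$ in the plane by using that, when the right hand side is a function $h(x_1)$, the partial Legendre transform satisfies the linear equation
\begin{equation}\label{eq:lin}
u^*_{11}+h(x_1)u^*_{22}=0.
\end{equation}
They applied a Liouville theorem to \eqref{eq:lin}. We use instead its exponentially decaying solutions, whose rate of decay can be lowered by making $h$ oscillate. This yields two exact solutions of one equation in $\R^3$ whose difference passes from one frequency to a higher one. Theorem \ref{thm:no} follows by joining infinitely many such pairs.

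The scheme of alternating between two directions while raising the frequency goes back to Pli\'s and Miller. To join the pieces we invert an underdetermined operator by a differential operator, as in Gromov \cite{G}, and solve Cauchy problems in shrinking analytic norms, as in Nirenberg \cite{N}. Part (i) of Theorem \ref{thm:yes} is suggested by the fact that the curvature of a Hessian metric is quadratic in the third derivatives of its potential (see Calabi \cite{Ca}). Its proof uses mollification at a scale tied to the Carleman parameter (compare Koch-Tataru \cite{KT}) and the substitution familiar from Sylvester-Uhlmann \cite{SU}. A gain over the Lipschitz condition for isotropic linear equations appears in recent work of Jeznach. Part (ii) combines the stream function of \cite{AM} with the $\log\log$ estimate for mappings of integrable distortion; see Iwaniec-\v Sver\'ak \cite{IS} and Manfredi-Villamor \cite{MV}.

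Section \ref{sec:leg} constructs the exact solutions and shows the mechanism behind the examples. Section \ref{sec:lin} treats the linearized problem needed to join them, and Theorem \ref{thm:no} is proved in Section \ref{sec:no}. The two parts of Theorem \ref{thm:yes} are proved in Sections \ref{sec:yes} and \ref{sec:two}, which are independent of the earlier ones.

\section{Solutions given by the partial Legendre transform}\label{sec:leg}

In Sections \ref{sec:leg}--\ref{sec:no}, points of $\R^3$ are written as $(x,y,t)$, and
\[
Q=\tfrac12(x^2+y^2+t^2),\qquad W=e^{-t}\cos y.
\]
We call $(u_+,u_-)$ a \emph{matched pair} if $\det\nabla^2u_+=\det\nabla^2u_-$. This property is preserved by adding an affine function to either member, and by the scaling $u_\pm\mapsto k^{-2}u_\pm(k\,\cdot)$. The basic example is $Q\pm\va W$. In the next pair, the difference contains the frequencies $1$ and $\kappa>1$, and the higher one decays more slowly.

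\begin{prop}\label{prop:exact}
Let $\beta>0$ be small, $0<\va\le\beta$, $\kappa=1+\beta$, and $\Xi(x)=e^{\beta\cos2\kappa x}\cos\kappa x$. There exist $\omega\in[1-2\beta,1-\beta/2]$ and a matched pair
\[
u_+=Q+G(x)+P_1(x,t),\qquad u_-=Q+G(x)+P_2(y,t)
\]
in $\{t>-2\}$ with the following properties. The functions $G,P_1,P_2$ are even in $x$ and $y$, have period $2\pi/\kappa$ in $x$ and $2\pi$ in $y$, and are holomorphic in $\{|\im x|,|\im y|<5,\ \re t>-2\}$. In this region $G=O(\beta)$, and
\begin{equation}\label{eq:P}
\begin{split}
P_1&=2\va\beta\,\Xi(x)e^{-\omega t}+O(\va^2\beta^2e^{-2\omega\re t}),\\
P_2&=-2\va e^{-t}\cos y+O(\va^2e^{-2\re t}).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Let $h(s)>0$, $\Gamma''=h$, and let $\Phi(s,q)$ be a solution of $\Phi_{ss}+h(s)\Phi_{qq}=0$ with small derivatives. Then
\[
a^*(s,q)=\tfrac12q^2-\Gamma(s)-\Phi(s,q)
\]
solves \eqref{eq:lin}. Its partial Legendre transform $a(s,t)=qt-a^*$, where $t=a^*_q$, satisfies $\det\nabla^2a=-a^*_{ss}/a^*_{qq}=h(s)$. Explicitly,
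\begin{equation}\label{eq:a}
a=\Gamma(s)+\tfrac12t^2+P,\qquad P=\Phi(s,q)-\tfrac12(q-t)^2,\qquad q=t+\Phi_q(s,q).
\end{equation}

Differentiating $\Xi$ twice gives $\Xi''+\omega^2h\,\Xi=0$, where
\[
\omega^2=\kappa^2(1-4\beta-2\beta^2),\qquad
h(x)=1+\frac{8\beta\cos2\kappa x+2\beta^2\cos4\kappa x}{1-4\beta-2\beta^2}.
\]
Thus $\omega=1-\beta+O(\beta^2)$. Since $h$ has mean one, $h=1+G''$ for an even trigonometric polynomial $G=O(\beta)$. We define $P_1$ by \eqref{eq:a} with this $h$, $\Gamma=x^2/2+G$ and $\Phi=2\va\beta\,\Xi(x)e^{-\omega q}$. We define $P_2$ by \eqref{eq:a} with $h\equiv1$, $\Gamma=y^2/2$ and $\Phi=-2\va e^{-q}\cos y$. In both cases the last equation in \eqref{eq:a} is solved by contraction in $|q-t|\le1$, throughout the stated complex region. This gives \eqref{eq:P} and the symmetries. Finally, the Hessians of $u_+$ and $u_-$ are block diagonal, and both have determinant $1+G''(x)$.
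\end{proof}

\section{The linearized equation near a decaying solution}\label{sec:lin}

Let $0<\va\le1/2$ and $u_\pm=Q+\psi\pm\va(W+V)$. For symmetric $3\times3$ matrices,
\[
\det(A+B)-\det(A-B)=2\cof A:B+2\det B.
\]
The only nonzero entry of $\cof\nabla^2W$ is the $xx$ entry, which equals $-e^{-2t}$. Hence $(u_+,u_-)$ is matched if and only if
\begin{equation}\label{eq:non}
\cL(\psi,V)+\mathcal N(\psi,V)=0,
\end{equation}
where
\begin{align*}
\cL(\psi,V)&=V_{tt}+V_{yy}+c(t)V_{xx}-H\psi,\qquad c(t)=1-\va^2e^{-2t},\\
H\psi&=\nabla^2W:\nabla^2\psi=e^{-t}\big[(\psi_{tt}-\psi_{yy})\cos y+2\psi_{ty}\sin y\big].
\end{align*}
Here $\mathcal N$ is a polynomial in $\nabla^2\psi$ and $\nabla^2V$ with terms of degree two and three only. Its coefficients are bounded constants, or such constants times entries of $\nabla^2W$.

We work in $\T\times[0,1]$, where $\T$ is the torus with period $2\pi/\nu$ in $x$ and $2\pi$ in $y$, and $1/2\le\nu\le2$. The functions $\psi$ and $V$ are real and even in $y$. All constants are independent of $\va$ and $\nu$. For a frequency $\zeta=(\xi,\eta)\in\nu\mathbb Z\times\mathbb Z$, put $|\zeta|=|\xi|+|\eta|$. For $I=[\tau,\tau+d]\subset[0,1]$ and $1+2d\le r\le4$, define
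\begin{align*}
\|h\|_{r,I}&=\sum_\zeta\sup_{t\in I}e^{(r-2(t-\tau))|\zeta|}|\hat h(\zeta,t)|,\\
[V]_{r,\tau}&=\sum_{\zeta\ne0}e^{r|\zeta|}\big(|\zeta|^2|\hat V(\zeta,\tau)|+|\zeta||\hat V_t(\zeta,\tau)|\big).
\end{align*}
The first norm is submultiplicative, and it bounds $h,h_x,h_y$ pointwise. The second measures the Cauchy data of $V$ modulo affine functions of $t$.

\begin{lem}\label{lem:cauchy}
The solution of $\cL(0,V)=h$ in $\T\times I$ with given Cauchy data on $\{t=\tau\}$ satisfies
\[
\|\nabla^2V\|_{r,I}\le C\big([V]_{r,\tau}+\|h\|_{r,I}\big).
\]
\end{lem}

\begin{proof}
We have $\hat V_{tt}=(\eta^2+c\xi^2)\hat V+\hat h$ and $0\le\eta^2+c\xi^2\le|\zeta|^2$. So $E=|\zeta|^2|\hat V|+|\zeta||\hat V_t|$ satisfies
\begin{equation}\label{eq:E}
E'\le|\zeta|E+|\zeta||\hat h|,\qquad|\hat V_{tt}|\le E+|\hat h|.
\end{equation}
With $p(t)=e^{(r-2(t-\tau))|\zeta|}$, we get $(pE)'\le|\zeta|(p|\hat h|-pE)$. Therefore $pE\le(pE)(\tau)+\sup_Ip|\hat h|$ on $I$, and it remains to sum over $\zeta$.
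\end{proof}

A differential operator in $(y,t)$, depending on $\va$ and on a parameter $|\xi|\ge1/2$, will be called \emph{admissible} if its order is bounded, its coefficients are trigonometric polynomials in $y$ of bounded degree, and each derivative of each coefficient is bounded for $0\le t\le1$ by a constant times a power of $|\xi|$. Compositions and formal adjoints of admissible operators are admissible.

\begin{lem}\label{lem:alg}
Let $A=\pa_t^2+\pa_y^2-\xi^2c(t)$. There are admissible operators $M_1,M_2$ such that $AM_1-HM_2=\mathrm{Id}$.
\end{lem}

\begin{proof}
Both $A$ and $H$ are formally self-adjoint, the latter because $\nabla^2W$ is divergence free. Write $S\equiv0$ if $S=S_1A+S_2H$ with admissible $S_1,S_2$. By taking adjoints, it suffices to prove $\mathrm{Id}\equiv0$.

Put $m=\xi^2c$, $\Delta_2=\pa_t^2+\pa_y^2$, $z=t+iy$, and
\[
\tilde H=\tfrac12e^{2t}H=e^z\pa_z^2+e^{\bar z}\pa_{\bar z}^2,\qquad
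X=e^t(\cos y\,\pa_t+\sin y\,\pa_y)=e^z\pa_z+e^{\bar z}\pa_{\bar z}.
\]
Since $\Delta_2=4\pa_z\pa_{\bar z}$, we have $\Delta_2\tilde H=(\tilde H+X)\Delta_2$. Hence
\[
0\equiv(\tilde H+X)\circ m=m\tilde H+(m+m')X+(m'+\tfrac12m'')e^t\cos y.
\]
Now $m'+\frac12m''=0$ and $m+m'=\xi^2(1+\va^2e^{-2t})$, so $X\equiv0$. Next,
\[
0\equiv\pa_tX=\tilde H+X+\tfrac12e^t\cos y\,\Delta_2\equiv\tfrac12me^t\cos y.
\]
As $m\ge\xi^2/2$, this gives $\cos y\equiv0$. Finally, $0\equiv X\circ\cos y-\cos y\,X=-e^t\sin^2y$. Thus $\mathrm{Id}=\cos^2y+\sin^2y\equiv0$.
\end{proof}

\begin{prop}\label{prop:control}
There are constants $C$ and $K\ge1$ with the following property. Let $1+3d\le r\le4$, and let Cauchy data with $[V]_{r,\tau}<\infty$ be given. Then $\cL(\psi,V)=0$ has a solution in $\T\times I$ with these data such that $\psi=0$ near both ends of $I$, $V$ is an affine function of $t$ near $t=\tau+d$, and
\begin{equation}\label{eq:cost}
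\|\nabla^2\psi\|_{r-d,I}+\|\nabla^3\psi\|_{r-d,I}+\|\nabla^2V\|_{r-d,I}\le Cd^{-K}[V]_{r,\tau}.
\end{equation}
\end{prop}

\begin{proof}
Let $V^0$ solve $\cL(0,V^0)=0$ with the given data. Let $\chi(t)$ equal $1$ near $\tau$ and $0$ near $\tau+d$, with $|\chi^{(l)}|\le C_ld^{-l}$. We treat each frequency $\xi$ separately.

\medskip

Case 1: $\xi\ne0$.

\medskip

Let $V^0_\xi(y,t)$ be the coefficient of $e^{i\xi x}$ in $V^0$. Then $g=A(\chi V^0_\xi)$ vanishes near both ends of $I$, and we take
\[
V_\xi=\chi V^0_\xi-M_1g,\qquad\psi_\xi=-M_2g.
\]
By Lemma \ref{lem:alg}, $AV_\xi-H\psi_\xi=0$.

\medskip

Case 2: $\xi=0$.

\medskip

This part of $V^0$ is an affine function of $t$, which we leave unchanged, plus a series in $e^{\pm l(t-\tau)}\cos ly$ with $l\ge1$. Let $D=\pa_t$, $N\ge1$, $a=N-1$ and $b=N+1$. Then
\[
H(2e^t\theta(t)\cos Ny)=(D-a)^2\theta\,\cos ay+(D+b)^2\theta\,\cos by.
\]
Consequently, for every function $h(t)$, the pair
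\begin{align*}
\psi&=2e^t(D+a)(D-b)h\,\cos Ny,\\
V&=(D-a)(D-b)h\,\cos ay+(D+a)(D+b)h\,\cos by
\end{align*}
solves $\cL(\psi,V)=0$. If $a\ge1$ and $h=\chi e^{-a(t-\tau)}/(2a(a+b))$, this pair equals $(0,e^{-a(t-\tau)}\cos ay)$ near $\tau$ and vanishes near $\tau+d$. The choice $h=\chi e^{b(t-\tau)}/(2b(a+b))$ does the same for $e^{b(t-\tau)}\cos by$, $b\ge2$. For the remaining term $e^{t-\tau}\cos y$, we use the solution
\[
\psi=e^t(D-1)h,\qquad V=(D+1)h\,\cos y,\qquad h=\tfrac12\chi e^{t-\tau}.
\]

\medskip

We add these solutions, and take the part which is real and even in $y$. In both cases the data at frequency $\zeta$ contribute only to boundedly many frequencies, at bounded distance from $\zeta$. By \eqref{eq:E} and the differential equation for $\hat V^0$, the derivatives of order at most three of these contributions are bounded by $C(|\zeta|/d)^{K_0}e^{|\zeta|(t-\tau)}E(\tau)$ for a fixed $K_0$. Since $|\zeta|^{K_0}\le Cd^{-K_0}e^{d|\zeta|}$, we obtain \eqref{eq:cost} with $K=2K_0$.
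\end{proof}

\begin{rem}\label{rem:rev}
The same proofs apply when the data are given at the right end of $I$, with $t-\tau$ in the norm replaced by the distance to that end.
\end{rem}

\section{Failure of unique continuation}\label{sec:no}

We first show that a matched pair close to $Q\pm\va W$ can be joined to it exactly.

\begin{prop}\label{prop:glue}
There are constants $\delta_0>0$ and $C$ with the following property. Let $(\psi^0,V^0)$ solve \eqref{eq:non} in $\T\times[0,1]$. Suppose that both functions are holomorphic and bounded by $\delta\le\delta_0$ in
\[
\{|\im x|<5,\ |\im y|<5,\ \operatorname{dist}(t,[0,1])<1\}.
\]
Then \eqref{eq:non} has a $C^{2,1}$ solution $(\psi,V)$ in $\T\times[0,1]$ such that
\begin{itemize}
\item $(\psi,V)$ agrees with $(\psi^0,V^0)$ up to second order on $\{t=0\}$;
\item for $t\ge3/4$, $\psi=0$ and $V$ is an affine function of $t$;
\item the second and third derivatives of $\psi$ and $V$ are bounded by $C\delta$.
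\end{itemize}
The same is true with $\{t=0\}$ and $t\ge3/4$ replaced by $\{t=1\}$ and $t\le1/4$.
\end{prop}

\begin{proof}
\emph{Step 1}: Correcting a solution of the linear equation.

\medskip

Suppose that $\cL(\psi,V^1)=0$ in $\T\times I$, and
\[
\|\nabla^2\psi\|_{r,I}+\|\nabla^3\psi\|_{r,I}+\|\nabla^2V^1\|_{r,I}\le s
\]
with $s$ small. We look for a solution $(\psi,V)$ of \eqref{eq:non} with $V=V^1+R$, where $R$ has zero Cauchy data at the left end of $I$. The equation is $\cL(0,R)=-\mathcal N(\psi,V^1+R)$. By Lemma \ref{lem:cauchy} and submultiplicativity, it is solved by contraction, and
\begin{equation}\label{eq:R}
\|\nabla^2R\|_{r,I}\le Cs^2.
\end{equation}
Equation \eqref{eq:non} is affine in $V_{tt}$ with coefficient close to $1$. So it expresses $V_{tt}$ as a smooth function of $y,t,\nabla^2\psi,\nabla V_x,\nabla V_y$, which vanishes when the last three do. The $x$ and $y$ derivatives of $\nabla^2V$ are bounded by $Cs$. Differentiating this expression in $t$, we conclude that $|\nabla^3V|\le Cs$. It also shows that two solutions with the same Cauchy data for $V$ and the same $\nabla^2\psi$ on a plane $\{t=\tau\}$ have the same $\nabla^2V$ there.

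\medskip

\emph{Step 2}: Iteration on thin layers.

\medskip

On $I=[0,1/4]$, take $\psi=\chi(t)\psi^0$, where $\chi=1$ near $0$ and $\chi=0$ near $1/4$. Let $V^1$ solve $\cL(\psi,V^1)=0$ with the Cauchy data of $V^0$. By Cauchy's estimates and Lemma \ref{lem:cauchy}, Step 1 applies with $r=4$ and $s=C\delta$. We obtain a solution of \eqref{eq:non} with $[V]_{7/2,1/4}\le C\delta$.

For $j\ge0$, set
\[
d_j=2^{-j-2},\qquad\tau_0=\tfrac14,\quad\tau_{j+1}=\tau_j+d_j,\qquad r_0=\tfrac72,\quad r_{j+1}=r_j-3d_j.
\]
Then $\tau_j\to3/4$ and $r_j\ge2$. Suppose that the solution has been constructed up to $\tau_j$, and let $e_j=[V]_{r_j,\tau_j}$. On $[\tau_j,\tau_{j+1}]$ we apply Proposition \ref{prop:control}, and then Step 1 with $r=r_j-d_j$ and $s_j=Cd_j^{-K}e_j$. At $\tau_{j+1}$, only $R$ contributes to $e_{j+1}$. Hence, by \eqref{eq:R},
\[
e_{j+1}\le C4^{Kj}e_j^2.
\]
If $\delta_0$ is small, induction gives $e_j\le8^{-Kj}e_0$ and $s_j\le C4^{-Kj}\delta$, so the construction continues for all $j$.

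The pieces fit together to second order, and their second and third derivatives are bounded by $Cs_j\to0$. Thus $\psi$ and $V$ are $C^{2,1}$ up to $t=3/4$, where their Hessians vanish. On this plane $V$ and $V_t$ are constant by periodicity, and $\psi=\psi_t=0$ because $\psi$ vanishes near each $\tau_j$. We extend $\psi$ by zero and $V$ by an affine function. The last assertion follows in the same way from Remark \ref{rem:rev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no}]
It suffices to treat $n=3$, since one can add the same quadratic polynomial in further variables to both functions.

\medskip

\emph{Step 1}: Raising the frequency once.

\medskip

Claim: Let $\beta>0$ be small, $0<\va\le\beta$ and $\kappa=1+\beta$. There exist $1\le l\le C\beta^{-1}\log(1/\beta)$, $0<\va_*\le\va\beta$, and a $C^{2,1}$ matched pair in $\R^2\times[0,l]$ such that
\begin{equation}\label{eq:block}
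|\nabla^2u_\pm-I|+|\nabla^3u_\pm|\le C\beta,
\end{equation}
and, up to affine functions,
\begin{align*}
u_\pm&=Q\pm\va e^{-t}\cos y&&\mbox{near }t=0,\\
u_\pm&=Q\pm\va_*\kappa^{-2}e^{-\kappa(t-l)}\cos\kappa x&&\mbox{near }t=l.
\end{align*}

Indeed, define $T$ by $e^{-T}=\beta^2e^{-\omega T}$, so that $1\le T\le4\beta^{-1}\log(1/\beta)$. For $1\le t\le T$ we use the pair of Proposition \ref{prop:exact}, which satisfies \eqref{eq:block}. By \eqref{eq:P}, this pair has the form $Q+\psi^0\pm\va(W+V^0)$ with
\[
\psi^0=G+\tfrac12(P_1+P_2)=O(\beta),\qquad V^0=\frac{P_1-P_2}{2\va}-W=O(\beta)
\]
in the complex region of Proposition \ref{prop:glue}. The last assertion of that proposition, with $\nu=\kappa$, provides the part $0\le t\le1$.

For the other end, let
\[
(x',y',t')=(\kappa y,\kappa x,\kappa(t-T)),\qquad\va'=\kappa^2\va\beta e^{-\omega T}.
\]
By \eqref{eq:P} and the choice of $T$, in the same complex region of the new variables,
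\[
\frac{\kappa^2(P_1-P_2)}{2\va'}=\Xi(y'/\kappa)e^{-\omega t'/\kappa}+O(\beta)=e^{-t'}\cos y'+O(\beta).
\]
So, up to an affine function, $\kappa^2u_\pm=Q+\psi^0\pm\va'(W+V^0)$ in these variables, again with $\psi^0,V^0=O(\beta)$. Proposition \ref{prop:glue} with $\nu=1/\kappa$ provides the part $0\le t'\le1$. The claim follows with $l=T+1/\kappa$ and $\va_*=e^{-1}\va'$.

\medskip

\emph{Step 2}: Repeating it infinitely often.

\medskip

Since $\al<1/2$, we can fix $p$ with $2<p<1/\al$. For $j\ge j_0$, where $j_0$ is large, let
\[
k_j=j^p,\qquad\beta_j=k_{j+1}/k_j-1\sim p/j.
\]
Start with $\va_{j_0}=\beta_{j_0}$. Given $\va_j\le\beta_j$, let $l_j$ and $\va_{j+1}$ be the numbers $l$ and $\va_*$ of Step 1. Then $\va_{j+1}\le\beta_j^2\le\beta_{j+1}$. Moreover,
\[
\sum l_j/k_j\le C\sum j^{1-p}\log j<\infty.
\]
Hence there are $t_j\uparrow0$ with $t_{j+1}-t_j=l_j/k_j$.

In the slab $S_j=\{t_j\le t\le t_{j+1}\}$, we place the pair of Step 1 rescaled by $k_j$, with $x$ and $y$ exchanged when $j$ is odd. On both sides of $\{t=t_j\}$, these pairs equal
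\[
Q\pm\va_jk_j^{-2}e^{-k_j(t-t_j)}\cos k_jz_j
\]
up to affine functions, where $z_j$ is $y$ for even $j$ and $x$ for odd $j$. After adding affine functions successively, we obtain a matched pair in $\{t_{j_0}\le t<0\}$ with
\[
|\nabla^2u_\pm-I|\le C\beta_j,\qquad|\nabla^3u_\pm|\le C\beta_jk_j\quad\mbox{in }S_j.
\]
Thus $u_\pm-Q$ is $C^2$ up to $\{t=0\}$, and has zero Hessian there. Subtracting an affine function from each of $u_\pm$, we can extend both by $Q$ to $\{t\ge0\}$.

Let $X\in S_j$, and let $X'$ have a larger or equal last coordinate. If $|X-X'|<1/k_{j+1}$, then $X'\in S_j\cup S_{j+1}$, and we use the bound for $\nabla^3u_\pm$. Otherwise we use the bound for $\nabla^2u_\pm-I$. In both cases,
\[
|\nabla^2u_\pm(X)-\nabla^2u_\pm(X')|\le C\beta_jk_{j+1}^\al|X-X'|^\al\le Cj_0^{p\al-1}|X-X'|^\al.
\]
For large $j_0$, the functions $u_\pm$ are therefore convex, and $\nabla^2u_\pm-I$ is as small in $C^\al$ as we wish. Their Hessians differ at each point $(0,0,t_j)$. Dilating the small ball $B_{|t_{j_0}|}$ to $B_1$ gives the theorem.
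\end{proof}

\section{Unique continuation for exponents above one half}\label{sec:yes}

The notation from here on is independent of the previous sections. Let $1/2<\al<1$, and let $\phi=|x|^2/2+\psi$ with $\|\psi\|_{C^{2,\al}(\R^n)}\le\delta$ small. Constants depend only on $n$ and $\al$. With an even mollifier $\eta$, put $\phi_0=|x|^2/2$ and $\phi_j=\phi_0+\psi*\eta_{2^{-j}}$ for $j\ge1$. Writing $\ell=2^{-j}$, we have $|\nabla^2\phi_j-\nabla^2\phi|\le C\delta\ell^\al$ and
\begin{equation}\label{eq:moll}
\begin{split}
|\nabla^m(\phi_{j+1}-\phi_j)|&\le C\delta\ell^{2+\al-m},\qquad m=1,2,3,\\
|\nabla^m\phi_j|&\le C\delta\ell^{2+\al-m},\qquad m=3,4.
\end{split}
\end{equation}
The Christoffel symbols of the metric $g_j=\nabla^2\phi_j$ are $\frac12g_j^{cd}\pa_{abd}\phi_j$, and they are not bounded as $j\to\infty$. The next lemma gives coordinates in which they are.

\begin{lem}\label{lem:coord}
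There are smooth maps $Z_j:\R^n\to\R^n$, converging in $C^1$ to a map $Z$, such that
\[
|Z_j-x|+|\nabla Z_j-I|+|\Hess_{g_j}Z_j|\le C\delta,\qquad|Z_j-Z|\le C2^{-j}.
\]
\end{lem}

\begin{proof}
We construct each component $\zeta_j$ separately, starting from a coordinate function $\zeta_0$. Let
\[
(S_j)_{ab}=(\Hess_{g_j}\zeta_j)_{ab}=\pa_{ab}\zeta_j-\tfrac12\pa_{abd}\phi_j\,g_j^{cd}\pa_c\zeta_j,
\]
and assume inductively that $|\nabla\zeta_j|\le2$ and $|S_j|\le1$. Then $|\nabla^2\zeta_j|\le C\ell^{\al-1}$ by \eqref{eq:moll}. So the bounded vector field $Y=g_j^{-1}(\nabla\zeta_j*\eta_\ell)$ satisfies
\[
|Y-g_j^{-1}\nabla\zeta_j|\le C\ell^\al,\qquad|\nabla Y|\le C\ell^{\al-1},\qquad|\nabla^2Y|\le C\ell^{\al-2}.
\]
With $h=\phi_{j+1}-\phi_j$, define $\zeta_{j+1}=\zeta_j+\frac12Y\cdot\nabla h$. Then
\[
|\zeta_{j+1}-\zeta_j|\le C\delta\ell^{1+\al},\qquad|\nabla(\zeta_{j+1}-\zeta_j)|\le C\delta\ell^\al,
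\]
and
\begin{align*}
\pa_{ab}(\zeta_{j+1}-\zeta_j)&=\tfrac12Y^dh_{abd}+O(\delta\ell^{2\al-1}),\\
\pa_{abd}\phi_{j+1}\,g_{j+1}^{cd}\pa_c\zeta_{j+1}-\pa_{abd}\phi_j\,g_j^{cd}\pa_c\zeta_j&=Y^dh_{abd}+O(\delta\ell^{2\al-1}).
\end{align*}
The leading terms cancel in $S_{j+1}-S_j$, which is therefore $O(\delta2^{-j(2\al-1)})$. These errors are summable because $\al>1/2$. For small $\delta$ the induction closes, and the lemma follows.
\end{proof}

Let $L_j=\dv(\cof\nabla^2\phi_j\,\nabla\,\cdot\,)$. For a large constant $\Lambda$ fixed below, put
\[
\varphi=e^{-\Lambda|Z|},\qquad k=2^j,\qquad\|w\|_k=\|e^{k\varphi}w\|_{L^2(\R^n)}.
\]

\begin{prop}\label{prop:carl}
Suppose that $w\in H^1$ and $F,h\in L^2$ are supported in $\{1/2\le|x|\le7/2\}$, and $L_jw=\dv F+h$. If $k\ge k_0(n,\al)$, then
\begin{equation}\label{eq:carl}
k\|w\|_k+\|\nabla w\|_k\le C\big(k^{1/2}\|F\|_k+k^{-1/2}\|h\|_k\big).
\end{equation}
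\end{prop}

\begin{proof}
\emph{Step 1}: For $w\in H^2$ with compact support in $\mathcal A=\{1/4<|x|<4\}$,
\begin{equation}\label{eq:c1}
k^{3/2}\|w\|_k+k^{1/2}\|\nabla w\|_k\le C\|\Delta_{g_j}w\|_k.
\end{equation}

This is the usual Carleman computation, which we include to show that no bound on the curvature is needed. By Lemma \ref{lem:coord}, replacing $\varphi$ by $\theta=e^{-\Lambda\rho}$, $\rho=|Z_j|$, changes the weight by a bounded factor. In this step all operations refer to $g_j$. In $\mathcal A$ we have $1/2\le|\nabla\rho|\le2$ and $|\Hess\rho|\le C$. Let $z=e^{k\theta}w$, $\mu=\Lambda^2\theta|\nabla\rho|^2$, and
\[
P_1=\Delta z+k^2|\nabla\theta|^2z,\qquad P_2=-2k\langle\nabla\theta,\nabla z\rangle-2k\mu z.
\]
Then $P_1+P_2=e^{k\theta}\Delta w+k(\Delta\theta-2\mu)z$. Integration by parts gives
\begin{align*}
\int P_1P_2={}&k\int\Big(2\Hess\theta(\nabla z,\nabla z)+(2\mu-\Delta\theta)|\nabla z|^2+2z\langle\nabla\mu,\nabla z\rangle\Big)\\
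&+k^3\int\Big(2\Hess\theta(\nabla\theta,\nabla\theta)+(\Delta\theta-2\mu)|\nabla\theta|^2\Big)z^2.
\end{align*}
Since $\Hess\theta=\Lambda^2\theta\,d\rho\otimes d\rho+O(\Lambda\theta)$, the right hand side is at least
\[
\int(\mu-C\Lambda\theta)\big(k|\nabla z|^2+k^3|\nabla\theta|^2z^2\big)-2k\int|\nabla\mu||z||\nabla z|.
\]
Fix $\Lambda$ so that $\mu-C\Lambda\theta\ge\mu/2$. Then $|\nabla\mu|\le C$, and \eqref{eq:c1} follows for large $k$ from $2P_1P_2\le(P_1+P_2)^2$.

\medskip

\emph{Step 2}: \eqref{eq:c1} holds with $L_j$ in place of $\Delta_{g_j}$.

\medskip

Let $\gamma=(\det g_j)^{1/4}$. Then
\[
\Delta_{g_j}(\gamma w)=\gamma^{-3}L_jw+w\Delta_{g_j}\gamma.
\]
By \eqref{eq:moll}, $|\nabla\gamma|\le Ck^{1-\al}$ and $|\Delta_{g_j}\gamma|\le Ck^{2-\al}$. We apply \eqref{eq:c1} to $\gamma w$. The error terms are absorbed for large $k$, since $2-\al<3/2$.

\medskip

\emph{Step 3}: Proof of \eqref{eq:carl}.

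\medskip

Let $z\in H^1(\R^n)$ solve $L_jz-M^2k^2z=\dv F$. The function $\varphi$ is bounded and Lipschitz. If $M$ is a large constant, testing with $e^{2k\varphi}z$ gives
\[
k\|z\|_k+\|\nabla z\|_k\le C\|F\|_k.
\]
Take $\chi\in C_c^\infty(\mathcal A)$ equal to $1$ near $\{1/2\le|x|\le7/2\}$. Since $\cof\nabla^2\phi_j$ is divergence free, $L_j\chi$ is bounded, and
\[
L_j(w-\chi z)=h-M^2k^2\chi z-2\cof\nabla^2\phi_j\nabla\chi\cdot\nabla z-zL_j\chi
\]
has norm at most $\|h\|_k+Ck\|F\|_k$. In particular $w-\chi z\in H^2$. Applying Step 2 to this function, we obtain \eqref{eq:carl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yes} (i)]
We may assume that $\al<1$.

\medskip

\emph{Step 1}: Reduction to a local statement.

\medskip

By Mooney \cite{M1}, if $f$ is locally bounded below by a positive constant, the set of points where a solution is not strictly convex has zero $\mathcal H^{n-1}$ measure. By Caffarelli \cite{C1,C2}, if $f$ is positive and $C^\al$, a solution is $C^{2,\al}$ near each point of strict convexity. So $u$ and $v$ are locally $C^{2,\al}$ outside a relatively closed set of zero $\mathcal H^{n-1}$ measure. Its complement $\Omega'$ is connected and dense in $\Omega$.

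Let $w=v-u$, and let $O$ be the interior of $\{w=0\}\cap\Omega'$. If $O\ne\Omega'$, some ball in $O$ touches $\pa O$ at a point $x_0\in\Omega'$. There $w$ vanishes to second order. Change coordinates linearly so that $\nabla^2u(x_0)=I$, and dilate a very small ball in $O$ tangent at $x_0$ to $B_1$. After subtracting an affine function from $u$ and $v$, we arrive at
\[
w=0\ \mbox{in }B_1,\qquad\|w\|_{C^{2,\al}(B_5)}\le\delta,\qquad u=\phi\ \mbox{in }B_4,
\]
with $\phi$ as above and $\delta$ as small as we wish. It suffices to prove that $w=0$ in $B_{3/2}$, for this contradicts $x_0\in\pa O$.

\medskip

\emph{Step 2}: An iteration.

\medskip

We have $\dv(a\nabla w)=0$, where $a=\int_0^1\cof(\nabla^2u+s\nabla^2w)\,ds$. Put $a_j=\cof\nabla^2\phi_j$ and
\[
E(r)=\sup\{|\nabla^2w(x)|:|Z(x)|\le r\}.
\]
Let $2\le r-\sigma<r\le3$ and $E(r)>0$. Choose $k=2^j$ with $1/2\le kE(r)\le1$. It is large because $E(r)\le\delta$, and
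\[
|a-a_j|\le C(k^{-\al}+E(r))\le Ck^{-\al}\quad\mbox{in }\{|Z|\le r\}.
\]
Let $\chi$ be a cutoff function which equals $1$ in $\{|Z|\le r-\sigma/4\}$ and $0$ in $\{|Z|\ge r\}$, with $|\nabla\chi|\le C/\sigma$. Then
\[
L_j(\chi w)=\dv\big((a_j-a)\nabla(\chi w)+wa\nabla\chi\big)+a\nabla w\cdot\nabla\chi.
\]
In \eqref{eq:carl}, the term $Ck^{1/2-\al}\|\nabla(\chi w)\|_k$ is absorbed. The other terms are supported in $\{|Z|\ge r-\sigma/4\}$. Comparing the weights, we find
\[
\|w\|_{L^2(\{|Z|\le r-\sigma/2\})}\le C\sigma^{-1}e^{-ck\sigma}.
\]
We now use the interpolation inequality
\[
|\nabla^2w(x)|\le C\big(s^{-2-n/2}\|w\|_{L^2(B_s(x))}+s^\al[\nabla^2w]_{C^\al(B_s(x))}\big)
\]
with $s=\frac\sigma4e^{-c_1k\sigma}$ and $c_1$ small. For some constants $c_2>0$ and $N$, it gives
\[
E(r-\sigma)\le C\sigma^{-N}e^{-c_2k\sigma}\le C\sigma^{-N-2}E(r)^2.
\]
Take $r_i=2+2^{-i}$. Then $E(r_{i+1})\le C2^{(N+2)i}E(r_i)^2$ and $E(r_0)\le\delta$. For small $\delta$ this forces $E(r_i)\to0$. Hence $\nabla^2w=0$ in $\{|Z|\le2\}\supset B_{3/2}$, and so $w=0$ in $B_{3/2}$.
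\end{proof}

\section{Unique continuation in the plane}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{thm:yes} (ii)]
In dimension two, generalized solutions of \eqref{eq:ma} under \eqref{eq:pinch} are strictly convex and $C^1$ (see \cite{F}), and they belong to $W^{2,1}_{loc}$ by De Philippis-Figalli \cite{DF}. Let $w=v-u$ vanish in a disc $B$, and put
\[
a=\cof(\nabla^2u+\nabla^2v),\qquad K=|a|+|a^{-1}|,\qquad J=a\nabla w\cdot\nabla w.
\]
Since $\det a\ge\lambda$ almost everywhere, $K$ and $J$ are locally integrable. For smooth functions, $\dv(a\nabla w)=2\det\nabla^2v-2\det\nabla^2u$. By mollification and the weak continuity of Monge-Amp\`ere measures, $\dv(a\nabla w)=0$ in our case. So $w$ has a stream function $\tilde w\in W^{1,1}_{loc}(\Omega)$ with
\[
\tilde w=0\ \mbox{in }B,\qquad dw\wedge d\tilde w=J\,dx,\qquad|\nabla w|^2+|\nabla\tilde w|^2\le KJ.
\]

For $\va>0$, let $\sigma=w^2+\tilde w^2+\va$ and $M(\sigma)=1/\log(e+1/\sigma)$. Then $M\le1$ and $M'=M^2/(\sigma(1+e\sigma))$, so
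\[
M'\le M^2/\sigma\le M'+e.
\]
The form $\Theta=\sigma^{-1}M(\sigma)(w\,d\tilde w-\tilde w\,dw)$ satisfies $|\Theta|^2\le(M'+e)KJ$, and
\[
d\Theta=2\Big(\frac{\va M}{\sigma^2}+\frac{\sigma-\va}{\sigma}M'\Big)J\,dx\ge2M'J\,dx.
\]
This identity holds in the sense of distributions, as one sees by approximating $w$ in $C^1$ and $\tilde w$ in $W^{1,1}$. Testing it with $\chi^2$, where $\chi\in C_c^\infty(\Omega)$, and using the Cauchy inequality, we get
\[
\int\chi^2M'J\le e\int\chi^2J+\int K|\nabla\chi|^2.
\]
Since $|\nabla\log M(\sigma)|\le2(M'KJ)^{1/2}$, the gradient of $\log M(\sigma)$ is bounded in $L^1_{loc}$ uniformly in $\va$. Now $\log M(\sigma)-\log M(\va)$ vanishes in $B$. By the Poincar\'e inequality, it is bounded in $L^1_{loc}(\Omega)$ uniformly in $\va$. But as $\va\to0$ it tends to $+\infty$ almost everywhere in $\{w\ne0\}$. Fatou's lemma shows that $w\equiv0$.
\end{proof}

\end{document}
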